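\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\begin{document}
\pagestyle{plain}

\title{Sub-balanced kernels and Chow-stability\\ of extremal orbifold surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a polarized surface with quotient singularities and an extremal orbifold metric is asymptotically relatively Chow-stable, in its ordinary projective embeddings, provided that its local rings satisfy a uniform version of Mumford's local stability. This covers rational double points and cyclic quotient singularities of multiplicity at most five. As a corollary, we decide asymptotic Chow-polystability for all K\"ahler-Einstein del Pezzo and Calabi-Yau surfaces with rational double points or cyclic quotient singularities. The extremal vector field is treated like the linear twist in Mabuchi's polybalanced kernels.
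\end{abstract}

\section{Introduction}

Throughout, $(X,L)$ is a {\it polarized orbifold surface}: $X$ is a normal complex projective surface with quotient singularities, and $L$ is an ample line bundle. Let $T$ be a maximal algebraic torus in $\operatorname{Aut}(X,L)$, and put
$$
V_m:=H^0(X,L^m),\qquad N:=\dim V_m,\qquad v:=m^2L^2/2 .
$$
We study the Chow form of $X$ in the ordinary projective space $\mathbb P^*(V_m)$.

Let $(R,\mathfrak m)$ be the local ring of a point of $X$. A {\it local filtration} is an increasing right-continuous family $J=(J_t)_{t\ge0}$ of ideals of finite colength, with finitely many jumps, all rational, and with $J_t=R$ for large $t$. Let $\delta(J)$ be the least such $t$. Put $J^{(j)}_t:=\sum_{t_1+\dots+t_j\le t}J_{t_1}\cdots J_{t_j}$ and
$$
w(J):=\int_0^\infty\dim R/J_t\;dt,\qquad
e(J):=\lim_{j\to\infty}j^{-3}\int_0^\infty\dim R/J^{(j)}_t\;dt .
$$
For integral jumps, these are the colength and one sixth of the multiplicity of the ideal $\bigoplus J_tx^t\subset R[x]$. Mumford \cite{Mu} calls $R$ {\it semistable} if $w(J)\ge e(J)$ for all $J$. We call $R$ {\it uniformly stable} if there is $c>0$ such that
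$$
w(J)-e(J)\;\ge\;c\,\delta(J)\qquad\text{for all }J.
\leqno{(1.1)}
$$

By \cite{Mu}, Proposition 3.12, asymptotic Chow-semistability forces every local ring to be semistable. For this reason the theorems of Donaldson \cite{D1} and Mabuchi \cite{M}, which deduce asymptotic stability from a canonical metric, fail for orbifolds (see Odaka \cite{O}). The problem is whether the local rings are the only new obstruction. We obtain

\medskip\noindent
{\bf Main Theorem}: {\em Suppose that $c_1(L)$ contains an extremal orbifold K\"ahler metric, and that the local ring of every singular point of $X$ is uniformly stable. Then $(X,L^m)$ is Chow-stable relative to $T$ for all $m\gg1$. The local hypothesis holds for rational double points, and for cyclic quotient singularities of multiplicity at most $5$.}

\medskip
For a one-parameter subgroup of $T$, choose the rational linearization for which the total weight on $V_m$ has no cubic term. This weight is then $\mathcal F_1m^2+\mathcal F_2m$, where $\mathcal F_1$ is a multiple of the Futaki invariant and $\mathcal F_2$ is the higher Futaki invariant (cf.~\cite{F}, \cite{DZ}).

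\medskip\noindent
{\bf Corollary A}: {\em Suppose that $c_1(L)$ contains an orbifold metric of constant scalar curvature, and that each singular point is a rational double point or a cyclic quotient singularity.

\smallskip\noindent
$(1)$ If all multiplicities are at most $5$, then $(X,L)$ is asymptotically Chow-polystable if and only if $\mathcal F_2$ vanishes on $T$. In particular, it is asymptotically Chow-stable if $\operatorname{Aut}(X,L)$ is finite.

\smallskip\noindent
$(2)$ If some multiplicity is at least $7$, then $(X,L^m)$ is Chow-unstable for $m\gg1$. The same holds for multiplicity $6$ if $K_X\cdot L<0$ or $K_X\equiv0$.}

\medskip
Part (2) is Mumford's obstruction. It is included because it makes the criterion complete when $K_X\cdot L<0$ or $K_X\equiv 0$.

\medskip\noindent
{\bf Corollary B}: {\em Every Gorenstein del Pezzo surface with a K\"ahler-Einstein orbifold metric is asymptotically Chow-polystable. A surface in the compact moduli spaces of K\"ahler-Einstein del Pezzo surfaces of \cite{OSS} is asymptotically Chow-polystable if and only if $\mathcal F_2=0$.}

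\medskip
The treatment of the extremal vector field follows Mabuchi \cite{M}. There the Bergman kernel is twisted by coefficients which are {\it linear} in a vector field. The first derivative of the Chow norm is then the trace of the twist against the weights, and it vanishes on the orthogonal complement of the torus. At a singular point the kernel has an error of order one, which no vector field can remove. We use a similar linear pairing, with the Toeplitz operator of a function. This function is Mabuchi's twist plus a part which we make {\it nonnegative}, up to a negligible error, rather than zero. Since the weights can be taken nonnegative, this is enough. The jets at the singular points are split off and treated by (1.1).

\medskip
For earlier results on singular surfaces, see Gieseker \cite{G} for canonical models with rational double points, and Lee-Li-Sturm-Wang \cite{LLSW} for the toric surfaces in \cite{OSS}, one of which is unstable. Recently Z.~Li \cite{Li} proved asymptotic Chow-stability of K3 surfaces with rational double points by an algebraic method, answering a question of Pandharipande. The theorems of Gieseker and Li, over $\mathbb C$, are special cases of Corollary A. Ross-Thomas \cite{RT} avoid the local obstruction by using weighted projective spaces. For smooth $X$, Main Theorem is due to Mabuchi \cite{M} and Seyyedali \cite{Se}. For stability of local rings see \cite{Mu}, Shah \cite{Sh} and Ma-Smirnov \cite{MS}. Our gluing follows Arezzo-Pacard \cite{AP}.

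\section{Relative Chow-stability}

Let $A$ be a very ample line bundle on a normal projective surface. A basis $s_i$ of $V=H^0(A)$ and rational {\it weights} $\lambda_i\ge0$ define a filtration $F^u:=\operatorname{span}\{s_i\,;\,\lambda_i\le u\}$. Let $F_j^u\subset H^0(A^j)$ be spanned by the products of $j$ of the $s_i$ of total weight at most $u$. Put
$$
w(F):=\sum\lambda_i=\int_0^\infty\!\operatorname{codim}F^u\,du,\qquad
e(F):=\lim_{j\to\infty}j^{-3}\int_0^\infty\!\operatorname{codim}F_j^u\,du .
$$
If an endomorphism $\Xi$ preserves every $F^u$, put $\langle\Xi,F\rangle:=\int_0^\infty\operatorname{tr}(\Xi\,|\,V/F^u)\,du$. For any inner product and any orthonormal basis adapted to $F$, this equals $\sum\lambda_i(\Xi s_i,s_i)$.

\medskip\noindent
{\em Definition \/$2.1$} (cf.~\cite{Sz}, \cite{M}). Let $G_m\subset\operatorname{SL}(V_m)$ be the connected group whose Lie algebra is the orthogonal complement of $\operatorname{Lie}(T)$, for the trace form, in its centralizer. Then $(X,L^m)$ is {\it Chow-stable relative to $T$} if the Chow form has closed $G_m$-orbit and finite stabilizer in $G_m$.

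\medskip
By \cite{Mu}, Theorem 2.9, and the Hilbert-Mumford criterion, it suffices for this to show that
$$
e(F)/v\;<\;w(F)/N
\leqno{(2.2)}
$$
for every $T$-invariant filtration $F$ of $V_m$ with $\min\lambda_i=0$ and $\max\lambda_i=1$ which is {\it orthogonal to $T$}. The last condition means that $\langle\Xi,F\rangle=w(F)\operatorname{tr}\Xi/N$ for all $\Xi$ induced by $\operatorname{Lie}(T)$.

Let $h$ be a metric on $A$ with K\"ahler curvature form $\omega=c_1(A;h)$. Write $dV:=\omega^2/2$ and $dd^c:=(\sqrt{-1}/2\pi)\partial\bar\partial$. For an $L^2$-orthonormal basis adapted to $F$, put
$$
\rho:=\sum|s_i|_h^2,\quad D:=\sum\lambda_i|s_i|_h^2,\quad
\omega_{\rm FS}:=\omega+dd^c\log\rho,\quad b:=1-\frac{\omega_{\rm FS}^2}{\rho\,\omega^2}.
$$
We also write $F$ for the matrix $\operatorname{diag}(\lambda_i)$. Let $\mathbf k:=(s_1,s_2,\dots)$ in a local frame, and let $\Pi(x)$ be the span of $\mathbf k$ and its first derivatives at $x$. For $s\geq 0$, let $\omega_s$ be the Fubini-Study form of the norm $|z|_s:=|e^{-sF/2}z|$, and put $n_s:=\operatorname{dist}_s(F\mathbf k,\Pi)^2/|\mathbf k|_s^2$.

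The function $s\mapsto\int(F\mathbf k,\mathbf k)_s|\mathbf k|_s^{-2}\,\omega_s^2/2$ has derivative $-\int n_s\,\omega_s^2/2$ and tends to $e(F)$. This is the convexity of the Chow norm; see \cite{Z}, \cite{PS}, \cite{D2}. Its value at $s=0$ is $\int(1-b)D\,dV$. Hence
$$
w(F)-e(F)\;=\;\int bD\,dV+H(F),\qquad H(F):=\int_0^\infty\!\!\int n_s\,\frac{\omega_s^2}{2}\,ds\;\ge\;0 .
\leqno{(2.3)}
$$

Finally, let $u_*$ be the least $u$ such that $F^u$ has no base point, and let $\tilde F$ have the weights $\min(\lambda_i,u_*)$. Then
$$
e(\tilde F)=e(F).
\leqno{(2.4)}
$$
Indeed, there is $j_0$ with $H^0(A^j)=(F^{u_*})^{j-j_0}\,V^{j_0}$ for all $j\ge j_0$. Applying this to the product of those factors of a monomial which lie outside $F^{u_*}$, we get $F_j^u\subset\tilde F_j^u\subset F_j^{u+j_0\max\lambda_i}$.

\section{Sub-balanced kernels}

For a K\"ahler form $\omega$ with Ricci form $\operatorname{Ric}\in c_1$, put $\sigma(\omega):=\operatorname{Ric}\wedge\,\omega/\omega^2$. Let $\omega_0=c_1(L;h_0)$ be the extremal metric, $\sigma_0:=\sigma(\omega_0)$, and $\bar\sigma$ its mean. By Calabi \cite{C}, we may assume that the compact torus in $T$ preserves $\omega_0$. Then $\theta:=\sigma_0-\bar\sigma$ is the potential of a field $\xi\in\operatorname{Lie}(T)$, which acts on $V_m$ by $\Xi s=\nabla_\xi s+m\theta s$. The eigenvalues of $\Xi$ are $O(m)$.

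From now on all weights lie in $[0,1]$. For a $T$-invariant filtration $F$, put
$$
\bar w:=\frac{w(F)}{m^2},\qquad
Q(F):=w(F)-e(F)-\frac{\bar\sigma}{m}\,w(F)-\frac{\langle\Xi,F\rangle}{m^2}.
$$
Distances are measured at level $m$, so that $X$ has diameter $O(\sqrt m)$. Constants $c,C>0$ are independent of $m$, $F$ and the parameters $K,K_0,K_1$ below, unless a subscript says otherwise.

\medskip\noindent
{\bf Lemma 3.1}: {\em Let $\omega=c_1(A;h)$ on a compact orbifold surface satisfy $\operatorname{Ric}\ge-\omega/2$. Suppose that, on the unit ball of a holomorphic chart about a smooth point $x$, the form $\ell^{-2}\omega$ is uniformly positive with bounded derivatives. Suppose also that $|\nabla^k\mathrm{Rm}|\le\kappa\ell^{-k}$ for $k\le2$, where $\kappa\le C\ell^{-2}$. If $\ell$ is large, then at $x$
$$
\rho=1+\sigma(\omega)+O(\kappa\ell^{-2}+\ell^{-6}),\qquad b=\sigma(\omega)+O(\kappa\ell^{-2}+\ell^{-6}),
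$$
and $\log\rho$ is bounded in $C^2$.}

\medskip\noindent
{\em Proof\/}: The construction in \cite{BBS} takes place in the chart, with large parameter $\ell^2$. Its only global input is H\"ormander's estimate, which follows from the Ricci bound. It gives $\rho=1+\sigma+a_2+O(\ell^{-6})$, with derivatives. By \cite{Lu}, $a_2$ is a combination of $\Delta\sigma$ and terms quadratic in the curvature. Substitute this into the definition of $b$. \qed

\medskip
We shall use the following estimate of a second difference. Let $\alpha,\beta$ be closed $(1,1)$-forms on a Euclidean ball of radius $\ell$ whose $k$-th derivatives are $O(a\ell^{-k})$ and $O(a'\ell^{-k})$, with $a,a'$ bounded. If the forms below are uniformly positive, then
$$
\sigma(\omega_{\rm euc}+\alpha+\beta)=\sigma(\omega_{\rm euc}+\alpha)+\sigma(\omega_{\rm euc}+\beta)+O(aa'\ell^{-2}).
\leqno{(3.2)}
$$

At a singular point $p$, choose a chart $\mathbb C^2/\Gamma$ in which $T$ acts linearly and $h_0=e^{-\varphi_0}$ with $\varphi_0=|z|^2+O(|z|^4)$. Put $y:=\sqrt m\,z$. Then $m\omega_0=\omega_{\rm euc}+O(|y|^2/m)$. To {\it cut off\/} a potential at radius $r$ means to subtract its value at a point with $|y|=r$ and then multiply by a cutoff function of scale $r$. The {\it outer radius} is a small fixed multiple of $\sqrt m$.

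For a nonempty set $S$ of boundedly many points, including the singular points (or a point over each of them), put $\varepsilon_m:=m^{-1}(1+\operatorname{dist}(\cdot,S))^{-2}$. For all metrics below, $D\le\rho\le C$ by the mean value inequality, and $\int D\,dV=w(F)$. Splitting the integral at distance $\bar w^{1/4}\sqrt m$, we get
$$
\int\varepsilon_mD\,dV=O(\bar w^{1/2}).
$$
For any metric $h$, write $\Xi s=\nabla^h_\xi s+\theta_hs$. Integration by parts gives
$$
(\Xi s,s)=\int(\theta_h-\operatorname{div}\xi)\,|s|_h^2\,dV .
\leqno{(3.3)}
$$
Outside a bounded region, the metrics below differ from $h_0^m$ by potentials whose first three derivatives are $O((1+\operatorname{dist}(\cdot,S))^{-1})$. Moreover $|\xi|=O(\sqrt m)$, and in the bounded region over a singular point $\xi$ is a fixed linear field. Thus $\theta_h-\operatorname{div}\xi=m\theta+O(m^2\varepsilon_m)$. By (2.3), we obtain the basic formula
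$$
Q(F)\;=\;H(F)+\int\Bigl(b-\frac{\sigma_0}{m}\Bigr)D\,dV+O(\bar w^{1/2}).
\leqno{(3.4)}
$$
In this paragraph the implied constants may depend on $K$ or $K_1$. The term $\sigma_0/m$ is Mabuchi's twist, and we call the kernel {\it sub-balanced\/} where $b\ge\sigma_0/m$.

For a singular point with local ring $(R,\mathfrak m)$, let $I_u\subset R$ be the ideal generated by $F^u$. Put
$$
a_k(F):=\frac1k\sum_p\int_0^1\dim R/(I_u+\mathfrak m^k)\;du .
$$

\medskip\noindent
{\bf Proposition 3.5}: {\em $(1)$ For $h=h_0^m$ we have $H(F)\le Q(F)+C$. Every filtration, invariant or not, satisfies $e(F)\le w(F)+Cm$.

\smallskip\noindent
$(2)$ Let $F=F(m)$ be a sequence with $Q(F)\le1$ and $\bar w\to0$. Then for every $k_1$ we have $\limsup_m\sum_{k\le k_1}a_k(F)\le C$, where $k$ runs over the powers of $2$ and $C$ is independent of $k_1$.}

\medskip\noindent
{\em Proof\/}: (1) Outside a fixed large ball $B$ about each singular point, Lemma 3.1 applies with $\kappa=C/m$ and $\ell$ comparable to the distance to the singular set. It gives $b-\sigma_0/m=O(\varepsilon_m+\ell^{-6})$, which has bounded integral. Inside, $\int_BbD\,dV\ge-\int_B\omega_{\rm FS}^2/2$. By Stokes' theorem this is bounded, since $\log\rho$ is bounded in $C^2$ on $\partial B$. Now apply (3.4) and (2.3).

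\smallskip
(2) We use a radial potential $f(t)$, $t=\log|y|^2$. Put $\tau=f'$ and $f''=P(\tau)/\tau$. Then $\sigma(dd^cf)=(2-P'')/2\tau$, and the volume form is proportional to $\tau\,d\tau$. Take
$$
P(0)=P'(0)=0,\qquad P''=2-\chi .
$$
Here $0\le\chi\le1$, $\chi=1$ on $[\tau_0,K_1]$, $\chi$ is supported in $[\tau_0/2,2K_1]$, and the functions $\tau^k\chi^{(k)}$ are bounded. The constant $\tau_0$ is large and fixed. Then $\tau^2/2\le P\le\tau^2$. The metric is flat near $0$, and after a translation of $t$ we have $f=|y|^2+O(\log|y|)$ at infinity.

Add $f-|y|^2$, cut off at the outer radius, to $m\varphi_0$. For $m$ large, Lemma 3.1 applies with $\ell=c\sqrt\tau$ and $\kappa=C\min(\tau^{-1},K_1\tau^{-2})+C/m$. With (3.2), it gives
$$
b-\sigma_0/m\;\ge\;\chi/2\tau-C\min(\tau^{-2},K_1\tau^{-3})-C_{K_1}\varepsilon_m\qquad(\tau\ge\tau_0).
$$
On $[\tau_0,K_1]$ the second term is absorbed by the first. Its integral over $\tau\ge K_1$ is bounded independently of $K_1$. The region $\tau\le\tau_0$ is treated as in (1). Thus (3.4) yields
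$$
\limsup_m\int_{\tau\le K_1}\frac{D}{1+\tau}\,dV\;\le\;C .
\leqno{(3.6)}
$$

Fix $n\geq 1$, and let $s$ be orthogonal to all sections which vanish to order $n$ in the chart at $p$. We claim that, for $m\gg1$,
$$
\|s\|^2\;\le\;C\int_{\tau\le2n+5}|s|_h^2\,dV ,
\leqno{(3.7)}
$$
with $C$ independent of $n$. Let $q$ be the Taylor polynomial of $s$ of degree less than $n$. Among sections with this polynomial, $s$ has least norm. Cut off $q$ at the outer radius and correct it by H\"ormander's estimate with a logarithmic pole at $p$. The correction is exponentially small in $m$, so $\|s\|^2\le2\|q\|_f^2$, where $\|\cdot\|_f$ is the $L^2$-norm of the radial model.

A homogeneous polynomial of degree $i<n$ has mass density proportional to $\tau e^{it-f}d\tau$. The logarithmic derivative of this density is $(i-\tau)/f''+1/\tau$, which is at most $-1/4$ for $\tau\ge2n+4$. So a fixed fraction of its mass lies in $\tau\le2n+5$. Homogeneous components are orthogonal on this ball for the model, and $h$ converges to the model there. This proves (3.7).

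Take $n=|\Gamma|k$. By Noether's bound on the degrees of generators, invariants vanishing to order $n$ lie in $\mathfrak m^k$. The functionals on $V_m$ which factor through $R/(I_u+\mathfrak m^k)$ are therefore represented by sections which satisfy (3.7) and are orthogonal to $F^u$. Since $D=\int_0^1\sum_{\lambda_i>u}|s_i|_h^2\,du$, we get $k\,a_k(F)\le C\int_{\tau\le Ck}D\,dV$. Divide by $k$, sum over the powers of $2$, and use (3.6) with $K_1\ge Ck_1$. \qed

\medskip
We next pass to the minimal resolution $Y\to X$.

\medskip\noindent
{\bf Lemma 3.8}: {\em On the minimal resolution of $\mathbb C^2/\Gamma$, there are an effective exceptional divisor $Z$ and a metric on $\mathcal O(-Z)$ whose curvature $\eta$ is K\"ahler, with the following properties. At infinity the potential is $|y|^2+\psi$ with $\partial^k\psi=O(|y|^{-k})$ for $k\ge1$. Everywhere, $\sigma(\eta)\ge c(1+|y|)^{-5}$.}

\medskip\noindent
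{\em Proof\/}: The resolution carries a scalar-flat ALE K\"ahler metric $\eta_0$, by \cite{Kr} for $\Gamma\subset\operatorname{SU}(2)$, by \cite{CS} for cyclic $\Gamma$, and by \cite{LV} in general. Its potential at infinity is $|y|^2+a\log|y|+O(|y|^{-1})$; see \cite{AP}, Lemma 7.2, and \cite{RS}, \cite{ALM}. By \cite{AP}, Section 5, the linearization of $\sigma$ maps the weighted space $C^{4,\alpha}_{1/2}$ onto $C^{0,\alpha}_{-7/2}$.

Let $\psi_1$ be a preimage of a smooth positive function equal to $|y|^{-5}$ at infinity. There the Euclidean bilaplacian of $\psi_1$ is $O(|y|^{-5})$. Convolution with the fundamental solution, Liouville's theorem and interior estimates give $\partial^k\psi_1=O(|y|^{-k})$ for $k\geq 1$. For small $\epsilon>0$, the metric $\eta_0+\epsilon\,dd^c\psi_1$ has the required curvature, since the nonlinear terms are $O(\epsilon^2|y|^{-6})$.

Adding small compactly supported forms dual to the exceptional curves makes the class rational. A rescaling makes it equal to $-Z$, with $Z$ integral. As $H^1(\mathcal O)=0$, the form is the curvature of a metric on $\mathcal O(-Z)$. By Hartogs' theorem, a pluriharmonic factor adjusts this metric to the given potential at infinity. \qed

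\medskip
We also write $Z$ for the sum of these divisors on $Y$. For $m\gg K\gg1$, the bundle $A:=L^m(-KZ)$ is very ample, and $V':=H^0(Y,A)$ is a $T$-invariant subspace of $V_m$. For filtrations of $V'$, define $Q$ by the same formula, with $e$ computed on $(Y,A)$.

\medskip\noindent
{\bf Proposition 3.9}: {\em There is $c_0>0$ such that the following holds for all large $K$ and all $m\ge m(K)$. Let $F'$ be a $T$-invariant filtration of $V'$. Let $x$ be a smooth point of $X$, and let $u_1\geq 0$ be such that $x$ is a base point of $F'^{\,u}$ for all $0\leq u<u_1$. Then $Q(F')\ge c_0u_1-C_K\bar w^{1/2}$.}

\medskip\noindent
{\em Proof\/}: We shall construct a metric on $A$ such that
$$
b-\sigma_0/m\;\ge\;c_1\mathbf 1_{B(x,1)}-C_K\varepsilon_m ,
\leqno{(3.10)}
$$
where $x\in S$ and $c_1>0$ is independent of $K$ and $x$. This suffices. Indeed, the unit section $s_x$ representing evaluation at $x$ is orthogonal to $F'^{\,u}$ for $u<u_1$, so $D\ge u_1|s_x|_h^2$. Since $|s_x|^2_h(x)=\rho(x)\ge1/2$, the mean value inequality gives $\int_{B(x,1)}D\,dV\ge cu_1$. Then (3.4) applies.

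\medskip\noindent
{\em Step \/$1$}. Put $\ell:=\sqrt K+|y|$ in the charts and $\ell:=\sqrt m$ elsewhere. Near each exceptional set use $\eta$ rescaled by $K$, with potential $|y|^2+K\psi(y/\sqrt K)$. Cut off the second term at the outer radius. Add $m\varphi_0-|y|^2$, cut off so as to vanish for $|y|\le C\sqrt K$. The result joins with $m\omega_0$ outside the charts.

By (3.2), the interaction of the two terms changes $\sigma$ by $O(K/m\ell^2)$. The inner and outer cutoffs change it by $O(1/m)$ and $O(K/m^2)$. Hence
$$
\sigma\;\ge\;\sigma_0/m+cK^{3/2}\ell^{-5}-C_K\varepsilon_m .
\leqno{(3.11)}
$$
Lemma 3.1 applies at scale $c\ell$ with $\kappa=C(K\ell^{-4}+1/m)$. Its error is $O(K\ell^{-6}+\varepsilon_m)$, and $K\ell^{-6}\le K^{-1}\cdot K^{3/2}\ell^{-5}$. So (3.11) also holds for $b$, with a smaller $c$, when $K$ is large.

\medskip\noindent
{\em Step \/$2$}. Put $r:=\ell(x)$. We arrange that, in addition,
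$$
\sigma\;\ge\;\sigma_0/m+cKr^{-4}-C_K\varepsilon_m\qquad\text{where }\ r/2\le\ell\le2r .
\leqno{(3.12)}
$$
If $r\le C_1\sqrt K$, or if $r$ is at least a quarter of the outer radius, this follows from (3.11). Here $C_1$ is a large constant. Otherwise we use the function
$$
g(y):=c'\bigl\{\log(1+|y|^2)+c''(1+|y|^2)^{-1/2}\bigr\}.
$$
On $\mathbb R^4$ we have $\Delta^2\log(1+|y|^2)=-96(1+|y|^2)^{-4}$ and $\Delta^2|y|^{-1}=-3|y|^{-5}$. Hence, for small $c''$ and then small $c'$,
$$
\sigma(\omega_{\rm euc}+t\,dd^cg)\;\ge\;c\,t\,(1+|y|)^{-5},\qquad0<t\le1 .
$$
Add the potential $Kg(y/r)$, with the same two cutoffs. It supplies the term $cKr^{-4}$ in (3.12). Its inner cutoff, and its interaction with the rescaled $\eta$, cost at most $C(\sqrt K/r)K^{3/2}\ell^{-5}$. This is absorbed in (3.11) when $C_1$ is large. The other errors are $O_K(\varepsilon_m)$, and the bound for $\kappa$ is unchanged.

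\medskip\noindent
{\em Step \/$3$}. On the ball $B(x,cr)$, choose normal coordinates $\zeta$ in which the metric is $\omega_{\rm euc}+O(\kappa|\zeta|^2)$, where $\kappa=C(Kr^{-4}+1/m)$. Add the potential $K_0\,g(\zeta/\sqrt{K_0})$, cut off at radius $cr/2$, where $1\ll K_0\ll K$. Put $\ell_x:=\sqrt{K_0}+|\zeta|$.

By (3.2), the interaction term is $O(\kappa K_0\ell_x^{-2})$. The cutoff costs $O(K_0r^{-4})$. The error in Lemma 3.1, now at scale $c\ell_x$, is $O(\kappa\ell_x^{-2}+K_0\ell_x^{-6})$. Fix $K_0$ so large that $K_0\ell_x^{-6}$ is absorbed as in Step 1. On the ball we obtain
$$
b-\frac{\sigma_0}m\;\ge\;\frac{cK}{r^4}+\frac{cK_0^{3/2}}{\ell_x^5}-\frac{CK_0K}{r^4\ell_x^2}-\frac{CK_0}{r^4}-C_K\varepsilon_m .
$$
For $K$ large, the fourth term is absorbed by half of the first. So is the third, where $\ell_x^2\ge2CK_0/c$. Elsewhere the third term is at most $C/K$, because $r\ge c\sqrt K$, and it is absorbed by half of the second. The remaining half of the second term gives (3.10), with $c_1=c/K_0$. \qed

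\section{Stability of local rings}

Let $(R,\mathfrak m)$ be a quotient singularity, with $Z$ as above. The exceptional curves are smooth and rational. Call an exceptional cycle $G$ {\it antinef\/} if $G\cdot E\le0$ for all of them. In this case $\mathcal O(-G)$ is globally generated and has no $H^1$, by Lipman \cite{Lip}, Theorem 12.1. Write $I(G):=H^0(\mathcal O(-G))$ and $\mathfrak a_k:=I(kZ)$. Then $\mathfrak a_k=\mathfrak a_1^k\subset\mathfrak m^k$, by \cite{Lip}, Theorem 7.1. For an ideal $I$, put $\operatorname{ord}I:=\max\{k\,;\,I\subset\mathfrak m^k\}$.

\medskip\noindent
{\bf Lemma 4.1}: {\em There is $C$ such that, for every nonzero ideal $I$ and every $K$,}
$$
\limsup_{j\to\infty}\,j^{-2}\dim R/(I^j+\mathfrak a_{jK})\;\le\;\dim R/(I+\mathfrak a_K)+C\{1+\min(\operatorname{ord}I,K)\}.
$$

\medskip\noindent
{\em Proof\/}: Choose cycles $0=Z_0<Z_1<\dots<Z_n=Z$ such that each $E_t:=Z_{t+1}-Z_t$ is an irreducible curve. Choose $k_0$ such that all $k_0Z+Z_t$ and $k_0Z+E_t$ are antinef. For $k\ge k_0$ and $G=kZ+Z_t$, we have $I(G)/I(G+E_t)=H^0(E_t,\mathcal O(-G))$. Let $U_{k,t}$ be the image of $I\cap I(G)$ in this space, and $h_{k,t}$ its codimension. Then
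$$
\sum_{k_0\le k<K}\sum_th_{k,t}\;\le\;\dim R/(I+\mathfrak a_K).
$$

The cycles $G':=jG+jk_0Z+iE_t$, with $k_0\le k<K-k_0$ and $0\le i<j$, form a chain from $2jk_0Z$ to $jKZ$. The image of $I^j\cap I(G')$ in $H^0(E_t,\mathcal O(-G'))$ contains
$$
U_{k,t}^{\,j}\cdot H^0(E_t,\mathcal O(-jk_0Z-iE_t)).
$$
If $U_{k,t}\ne0$, its fixed divisor on $E_t\cong\mathbb P^1$ has degree at most $h_{k,t}$. For large $j$, the base point free pencil trick shows that the product contains all sections divisible by $j$ times that divisor. Its codimension is then at most $jh_{k,t}$. If $U_{k,t}=0$, the whole space has dimension at most $j(h_{k,t}+C)$. Summing, and using $\dim R/\mathfrak a_{2jk_0}\le Cj^2$, we get the lemma with the error $C(1+\#\{(k,t)\,;\,k<K,\ U_{k,t}=0\})$.

Take $f\in I$ of order $\operatorname{ord}I$. By Izumi's theorem, the exceptional part $G_f$ of its divisor has coefficients at most $C\operatorname{ord}I$. For $k\ge C(1+\operatorname{ord}I)$, the cycle $G-G_f$ is therefore antinef. The product of $f$ with a general element of $I(G-G_f)$ then shows that $U_{k,t}\ne0$. \qed

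\medskip
Semistability of rational double points and of many toric rings is known; see \cite{Mu}, \cite{MS}. We need the following uniform form.

\medskip\noindent
{\bf Lemma 4.2}: {\em Inequality $(1.1)$ holds with $c=1/2$ for a rational double point. It holds with $c=1-\mu/6$ for a cyclic quotient singularity of multiplicity $\mu\le5$.}

\medskip\noindent
{\em Proof\/}: Let $R$ be a rational double point. Let $0=t_0<\dots<t_n=\delta(J)$ be $0$ and the jumps of $J$, and put $l_i:=\dim R/J_{t_i}$. Take a resolution $Y'$ on which each $J_{t_i}$ generates an invertible ideal $\mathcal O(-G_i)$. Since $K_{Y'}$ is effective and exceptional, Riemann-Roch gives
$$
l_i\;\ge\;-G_i\cdot(G_i+K_{Y'})/2\;\ge\;-G_i^2/2 .
$$
For $t=(1-s)t_i+st_{i+1}$, the ideal $J^{(j)}_{jt}$ contains $J_{t_i}^{j-\lfloor sj\rfloor}J_{t_{i+1}}^{\lfloor sj\rfloor}$. The intersection form is negative definite, so
$$
\limsup_j\,j^{-2}\dim R/J^{(j)}_{jt}\;\le\;-\{(1-s)G_i+sG_{i+1}\}^2/2\;\le\;(1-s)l_i+sl_{i+1}\;\le\;l_i-s .
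$$
Integration gives $e(J)\le w(J)-\delta(J)/2$.

Now let $R$ be toric. Passing to initial ideals preserves $w$ and $\delta$, and does not decrease $e$. So assume that $J$ is monomial, and let $\lambda(a)$ be the least $t$ such that $J_t$ contains the monomial with exponent $a$. The cone of exponents has $\mu+1$ semigroup generators, whose rays divide it into $\mu$ unimodular cones. Give each of these its standard triangulation by unimodular triangles. The origin lies in $\mu$ triangles, and every other lattice point in at most $6$.

A lattice point of $j$ times a triangle is a sum of $j$ of its vertices. Hence $e(J)$ is at most the integral of the piecewise linear interpolation of $\lambda$. Each triangle contributes one sixth of the sum of the values at its vertices. Therefore $e(J)\le w(J)-(1-\mu/6)\lambda(0)$, and $\lambda(0)=\delta(J)$. \qed

\section{Proof of Main Theorem}

The last assertion is Lemma 4.2. Suppose that the first fails for infinitely many $m$. Then there are filtrations $F=F(m)$, as in (2.2), with $w(F)/N\le e(F)/v$. We pass to subsequences freely.

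By Riemann-Roch, $1-v/N=\bar\sigma/m+O(m^{-2})$. For $h=h_0^m$, Lemma 3.1 gives $\int|\rho-1|\,dV=O(m)$. So (3.3) gives $\operatorname{tr}\Xi=O(m^2)$, and orthogonality gives $\langle\Xi,F\rangle=O(w(F))$. Hence
$$
Q(F)\;\le\;C\bar w .
\leqno{(5.1)}
$$
The proof has four steps. The first two show that $\bar w\to0$, and use $h=h_0^m$.

\medskip\noindent
{\em Step \/$1$}. We show that $d:=D/\rho$ converges to a constant. We have $0\le d\le1$, and $H(F)\le C$ by (5.1) and Proposition 3.5. The norms $|\cdot|_s$ are uniformly equivalent for $s\le1$, so $\int n_0\,\omega_{\rm FS}^2\le C$.

Let $\Omega$ be a relatively compact open subset of the smooth locus. On $\Omega$ we have $\omega_{\rm FS}/m\to\omega_0$ smoothly. Let $\mathcal D:=\bar\partial\nabla^{1,0}$ for $\omega_{\rm FS}$. At $x\in\Omega$, choose normal coordinates and a frame in which $\mathbf k$ and its first derivatives are orthonormal and its second derivatives are orthogonal to $\Pi(x)$. The second derivatives are bounded, by the Gauss equation. Up to normalizing constants, at $x$ we have
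$$
|(F-d)\mathbf k|^2=n_0+|\partial d|^2,\qquad(\mathcal Dd)_{ab}=(F\mathbf k,\partial_a\partial_b\mathbf k).
\leqno{(5.3)}
$$
Thus $|\mathcal Dd|^2\le Cn_0$. In complex dimension two, $\int|\mathcal Dd|^2dV$ is scale invariant. By ellipticity, $d$ is therefore bounded in $W^{2,2}_{\rm loc}$ for the fixed metric $\omega_0$. It converges, weakly in $W^{2,2}_{\rm loc}$ and strongly in $L^2(X)$, to a function $d_\infty$. At level $m$, we also get
$$
\int_\Omega(n_0+|\partial d|^2)\,dV=O(m).
\leqno{(5.4)}
$$

Let $\gamma(x)$ be the largest value of $|(F-d(x))z|$, where $z$ runs over $\mathbf k$ and its first and second derivatives at $x$. By (5.3) and Cauchy's estimate,
$$
\gamma(x)^2\;\le\;C\int_{B(x,1)}\bigl(n_0+|\partial d|^2+|d-d(x)|^2\bigr)\,dV .
$$
So (5.4), on a slightly larger set, gives $\int_\Omega\gamma^2dV=O(m)$. Since the volume has order $m^2$, $\gamma$ tends to $0$ in measure for $\omega_0$.

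Fix $s_1>0$. Where $\gamma(x)$ is small in terms of $s_1$, the operators $e^{\pm s(F-d(x))/2}$, $0\leq s\le s_1$, move these vectors very little. Hence $\omega_s\ge\omega_{\rm FS}/2$ at $x$. Since $\partial_a\partial_b\mathbf k$ is orthogonal to $\Pi$, we also have
$$
|(F\mathbf k,\partial_a\partial_b\mathbf k)|\;\le\;\operatorname{dist}_s(F\mathbf k,\Pi)\cdot|e^{sF/2}\partial_a\partial_b\mathbf k|\;\le\;Cn_s^{1/2},
$$
with $C$ independent of $s_1$. Thus $cs_1\int|\mathcal Dd|^2dV\le H(F)\le C$, where the integral omits from $\Omega$ a set whose $\omega_0$-measure tends to $0$. By weak lower semicontinuity, $\|\mathcal Dd_\infty\|^2_{L^2(\Omega)}\le C/s_1$. As $s_1$ is arbitrary, $\mathcal Dd_\infty=0$.

By Hartogs' theorem, $d_\infty$ is a real holomorphy potential on the orbifold. It is invariant under the compact torus, so by maximality its field lies in $\operatorname{Lie}(T)$. Let $\Xi'$ be induced by an element of $\operatorname{Lie}(T)$ with potential $\theta'$ of mean zero. Orthogonality gives $\langle\Xi',F\rangle=O(m^2)$ as above, while (3.3) gives
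$$
m^{-3}\langle\Xi',F\rangle\;\to\;\int\theta'd_\infty\,\omega_0^2/2 .
$$
So this integral vanishes, and $d_\infty$ is a constant $\delta$.

\medskip\noindent
{\em Step \/$2$}. We show that $\delta=0$. Suppose that $\delta>0$. By (5.1),
$$
e(F)\;\ge\;w(F)-O(m)\;=\;(\delta-o(1))\,v .
$$
By (5.3) and (5.4), $\sum(\lambda_i-\delta)^2=\int|(F-\delta)\mathbf k|^2|\mathbf k|^{-2}\rho\,dV=o(m^2)$. For a fixed small rational $\epsilon>0$, the subspace $U:=F^{\delta+\epsilon}$ thus has codimension $o(m^2)$.

Let $F_U$ have weight $0$ on $U$ and weight $1$ on a complement. By Proposition 3.5, $e(F_U)=o(m^2)$. Put $W_j:=(F_U)_j^{\epsilon j}$. Since $\epsilon j\operatorname{codim}W_j\le\int\operatorname{codim}(F_U)_j^u\,du$, we have
$$
\liminf_j\,j^{-2}\dim W_j\;\ge\;v-e(F_U)/\epsilon\;=\;(1-o(1))\,v .
$$
Put $\delta':=\delta+2\epsilon$, and let $s$ be a section of weight $0$. Then $s^{j-i}W_i\subset F_j^{i\delta'}$ for $i\le j$. So $F_j^{ju}$ has dimension asymptotically at least $\min(u/\delta',1)^2(1-o(1))\,vj^2$. It follows that $e(F)\le(2\delta'/3+o(1))\,v$, which is a contradiction for small $\epsilon$.

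Hence $\bar w\to0$, and $Q(F)\le o(1)$ by (5.1). By (2.4), the truncation $\tilde F$ satisfies
$$
Q(F)-Q(\tilde F)=(1+O(1/m))\{w(F)-w(\tilde F)\}\;\ge\;(1-u_*)/2 .
$$
It now suffices to prove that, for some $c>0$,
$$
\liminf_m\,\{Q(\tilde F)-c\,u_*\}\;\ge\;0 ,
\leqno{(5.5)}
$$
because then $Q(F)\ge\min(c,1/2)-o(1)$. We rename $\tilde F$ as $F$. We still have $\bar w\to0$ and $Q(F)\le1$.

\medskip\noindent
{\em Step \/$3$}. Fix a large $K$, and let $F'$ be the restriction of $F$ to $V'$. For large $m$ we have $V_m/V'=\bigoplus_pR/\mathfrak a_K$. Therefore
$$
w(F)\;\ge\;w(F')+\sum_p\int_0^1\dim R/(I_u+\mathfrak a_K)\,du .
\leqno{(5.6)}
$$
Next, the restriction of $F_j^u$ to $H^0(Y,A^j)$ contains $(F')_j^u$. The quotient of $H^0(X,L^{mj})$ by this subspace is $\bigoplus_pR/\mathfrak a_{jK}$. By Kodaira vanishing on $Y$, there is a constant $n_0$ such that, for $i:=\lceil n_0jK/m\rceil$ and $j$ large, the products of $i$ sections of $V_m$ map onto $\bigoplus_pR/\mathfrak a_{jK}$. These products have weight at most $i$. So the image of $F_j^{u+i}$ contains the image of $\bigoplus_pI^{(j-i)}_u\supset\bigoplus_pI^{(j)}_u$. Since $i\dim R/\mathfrak a_{jK}=O(j^3K^3/m)$, we obtain
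$$
e(F)\;\le\;e(F')+\sum_p\limsup_j\,j^{-3}\int_0^\infty\dim R/(I^{(j)}_u+\mathfrak a_{jK})\,du+O(K^3/m).
\leqno{(5.7)}
$$
The other two terms of $Q$ differ for $F$ and $F'$ by $O(K^2/m)$, because $\dim V_m/V'=O(K^2)$.

At $p$, let $u_0$ be the least $u$ with $I_u\supset\mathfrak a_K$, and $u_p$ the least $u$ with $I_u=R$. Then $J_t:=I_{u_0+t}$ is a local filtration with $\delta(J)=u_p-u_0$. In (5.7), use $I^{(j)}_{ju_0+t}\supset J^{(j)}_t$ above the level $ju_0$, and $I^{(j)}_{ju}\supset I_u^j$ below it. Apply (1.1) to the first part and Lemma 4.1 to the second. With (5.6), this gives
$$
Q(F)\ge Q(F')+\sum_p\Bigl\{c(u_p-u_0)-C\!\int_0^{u_0}\!\bigl(1+\min(\operatorname{ord}I_u,K)\bigr)du\Bigr\}-o(1).
\leqno{(5.8)}
$$

\medskip\noindent
{\em Step \/$4$}. Let $k$, $K'$ and $K$ be powers of $2$, with $K'<K$. By Proposition 3.5 and a diagonal argument, we may assume that $a_k(F)\to a_k^\infty$ for each $k$, where
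$$
\sum_ka_k^\infty<\infty .
$$
If $u<u_0$, then $I_u\not\supset\mathfrak m^K$. By Nakayama's lemma, $\dim R/(I_u+\mathfrak m^K)\ge K$. Hence $u_0\le a_K(F)$. If $\operatorname{ord}I_u\ge k$, then $\dim R/(I_u+\mathfrak m^k)\ge k^2/2$. So the set of such $u$ has measure at most $2a_k(F)/k$. Consequently
$$
\int_0^{u_0}\bigl(1+\min(\operatorname{ord}I_u,K)\bigr)\,du\;\le\;(1+K')\,a_K(F)+4\sum_{K'\le k\le K}a_k(F).
$$
Given $\epsilon>0$, choose first $K'$ and then $K$ so that the limit of the right-hand side is less than $\epsilon$. Then (5.8) becomes
$$
Q(F)\;\ge\;Q(F')+c\sum_pu_p-C\epsilon-o(1).
$$

If $u_*>0$, there is a point $x$ which is a base point of $F^u$ for all $u<u_*$. If $x$ is a singular point $p$, then $u_p=u_*$, and $Q(F')\ge-o(1)$ by Proposition 3.9 with $u_1=0$. The same bound for $Q(F')$ suffices if $u_*=0$. If $x$ is smooth, then $Q(F')\ge c_0u_*-o(1)$ by Proposition 3.9. The constants $c$, $c_0$ and $C$ do not depend on $K$. Letting $\epsilon\to0$, we obtain (5.5), as required. \qed

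\section{Proof of Corollaries}

\noindent
{\em Proof of Corollary A\/}: (1) The weight polynomial has no constant term, since $T$ acts trivially on $H^i(X,\mathcal O_X)=H^i(Y,\mathcal O_Y)$. The scalar curvature is constant, so $\mathcal F_1=0$ (cf.~\cite{RT}). The weight of a one-parameter subgroup of $T$ on the Chow form is thus a nonzero multiple of $\mathcal F_2$. If $\mathcal F_2\ne0$, the Chow form is unstable.

Otherwise it is fixed by the torus $T'\subset\operatorname{SL}(V_m)$ which covers $T$. The centralizer of $T'$ is $G_m\cdot T'$, and its orbit is closed by Main Theorem. By Luna \cite{Lun}, an orbit of a reductive group is closed if the orbit of the centralizer of a reductive subgroup of the stabilizer is closed. So the $\operatorname{SL}(V_m)$-orbit is closed. If $\operatorname{Aut}(X,L)$ is finite, then $T$ is trivial and Main Theorem gives stability directly.

\smallskip
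(2) Let $p$ have multiplicity $\mu$. Give weight $0$ to the sections vanishing at $p$, and weight $1$ to one further section. Then $w=1$ and $e=\mu/6$, so $X$ is unstable when $\mu/6>v/N$. For $\mu\ge7$ this holds for large $m$. For $\mu=6$ it holds when $N>v$, and
$$
N-v=-m\,K_X\cdot L/2+\chi(\mathcal O_X).
$$
This settles the case $K_X\cdot L<0$. If $K_X\equiv0$, the metric is Ricci-flat and holomorphic $1$-forms are parallel. They vanish at $p$, since $\Gamma$ fixes no nonzero covector. Hence $\chi(\mathcal O_X)\ge1$. \qed

\medskip\noindent
{\em Proof of Corollary B\/}: Let $X$ be Gorenstein, and give $L=K_X^{-1}$ its natural linearization. By Serre duality, the weight polynomial changes sign under $m\mapsto-1-m$. It vanishes at $0$, so it equals $a\,m(m+1)(2m+1)$ for some $a$. The Hilbert polynomial is $K_X^2\,m(m+1)/2+1$, and normalization gives $\mathcal F_1=a$. Hence $a=0$ and $\mathcal F_2=0$, and Corollary A applies.

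By \cite{OSS}, the surfaces in the compact moduli spaces have $\mathbb Q$-Gorenstein smoothable quotient singularities with $|\Gamma|\cdot K_X^2<12$. Apart from rational double points, only $\frac14(1,1)$, $\frac18(1,3)$ and $\frac19(1,2)$ can occur. Their multiplicities are $4$, $4$ and $5$, so Corollary A applies again, with $L$ a Cartier multiple of $K_X^{-1}$. \qed

\section{Concluding Remarks}

Main Theorem asks for uniform stability of the local rings, while Mumford's necessary condition is semistability. For the singularities in Corollary A, the gap consists of the points of multiplicity $6$. There the filtration in the proof of part (2) shows that the answer depends on the sign of $N-v$. Our argument does not decide this case when $N<v$. We have also not determined which non-cyclic, non-Gorenstein quotient singularities satisfy (1.1). Finally, the proof is by compactness and gives no effective bound for $m$.

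Formula (2.3) holds in every dimension. The restriction to surfaces enters in Lemmas 3.8 and 4.1, and in the fact that an error $O(m^{-2})$ in the kernel is harmless. In dimension $n$, the higher order terms of Mabuchi's expansion would be needed to reach $O(m^{-n})$. This leads to the following:

\medskip\noindent
{\bf Problem}: {\em Does Main Theorem hold in every dimension for extremal orbifolds with isolated singularities?}

\end{document}
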